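\documentclass[12pt]{article}

\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\comp}{\mathbb{C}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\sat}{\operatorname{Sat}}

\title{Metric entropy of bounded holomorphic functions\\ on an arbitrary complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract.}
Kolmogorov asked for the asymptotics of the metric entropy, on a compact set, of the holomorphic functions bounded by one on a domain.
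We determine it for every non-pluripolar compact subset of every connected complex manifold, and for every algebra of bounded holomorphic functions.
The leading coefficient is the Monge-Amp\`ere mass of an extremal function built from the algebra.
We then characterize the bounded hyperconvex domains on which this mass is the Bedford-Taylor capacity, and show that they include all smoothly bounded pseudoconvex domains.

\tableofcontents

\section{Introduction}\label{sect_intro}

The \textit{metric entropy} $H_{\varepsilon}(\cdot)$ of a totally bounded subset of a metric space is the logarithm of the smallest number of balls of radius $\varepsilon$ that cover it.
In this article we find its leading term, as $\varepsilon \to 0$, for sets of bounded holomorphic functions.

Let $\Omega$ be a connected complex manifold of dimension $n$, let $K \subset \Omega$ be a non-empty compact set, and let $H^{\infty}(\Omega)$ be the algebra of bounded holomorphic functions on $\Omega$.
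Fix a subalgebra $A$ with $\comp \subsetneq A \subset H^{\infty}(\Omega)$, not necessarily closed.
By Montel's theorem, the set
\begin{equation}
	A_K := \big\{ f|_K : f \in A,\ \|f\|_{\Omega} \leq 1 \big\}
\end{equation}
is totally bounded in the space $\mathscr{C}(K)$ of continuous functions with the sup-norm.
For $A = H^{\infty}(\Omega)$, we denote it by $A_K^{\Omega}$.
The \textit{problem of Kolmogorov}, see \cite{KT, ZakSurvey}, asks whether $H_{\varepsilon}(A_K^{\Omega})/(\log \varepsilon^{-1})^{n+1}$ has a limit, and what this limit is.

Our answer involves two objects.
The first is the \textit{extremal function}
\begin{equation}\label{eq_gamma}
	\gamma_K := \sup \Big\{ \frac{1}{t} \log |f| : t > 0,\ f \in A,\ \|f\|_{\Omega} \leq 1,\ \|f\|_K \leq e^{-t} \Big\}.
\end{equation}
Its upper semicontinuous regularization $u_K := \gamma_K^*$ is plurisubharmonic (\textit{psh}), with values in $[-1, 0]$.

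The second accounts for the possibility that $A$ does not separate points.
The \textit{rank} $r \in \{1, \ldots, n\}$ of $A$ is the maximum over $x \in \Omega$ of $\dim \{ df(x) : f \in A \}$.
Let $Z$ be the proper analytic subset where this dimension is smaller than $r$.
By Proposition \ref{prop_red}, there is a unique surjective holomorphic submersion $\pi : \Omega \setminus Z \to Y$ onto an $r$-dimensional manifold such that the functions of $A$ descend to $Y$ and separate its points outside a pluripolar set.
The function $u_K$ descends as well, and we put
\begin{equation}\label{eq_ca}
	\mu_K := (dd^c u_K)^r \ \text{ on } Y, \qquad C_A(K) := \mu_K(Y).
\end{equation}
For $A = H^{\infty}(\Omega)$, we write $C_b(K, \Omega)$ for $C_A(K)$.
Finally, the \textit{Kolmogorov width} $d_m(A_K)$ is the infimum of $\sup_{f \in A_K} \operatorname{dist}(f, E)$ over the subspaces $E \subset \mathscr{C}(K)$ of dimension at most $m$.
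Our main result is the following.

\begin{thm}\label{thm_main}
	For any $\Omega$, $A$ and $K$ as above, the measure $\mu_K$ is finite and carried by $\pi(K \setminus Z)$, and
	\begin{equation}\label{eq_main}
		\lim_{\varepsilon \to 0} \frac{H_{\varepsilon}(A_K)}{(\log \varepsilon^{-1})^{r+1}} = \frac{2\, C_A(K)}{(r+1)!}.
	\end{equation}
	We have $C_A(K) > 0$ if and only if $u_K \not\equiv 0$, which holds whenever $K$ is non-pluripolar.
	In this case,
	\begin{equation}\label{eq_widths}
		\lim_{m \to \infty} \frac{-\log d_m(A_K)}{m^{1/r}} = \Big( \frac{r!}{C_A(K)} \Big)^{1/r}.
	\end{equation}
\end{thm}

\begin{rem}
	a) The limit in the problem of Kolmogorov therefore always exists.
	Suppose that $H^{\infty}(\Omega)$ separates points, as it does for every relatively compact domain in a Stein manifold.
	Then $r = n$, $Y = \Omega \setminus Z$, and (\ref{eq_main}) becomes
	\begin{equation}\label{eq_main_bdd}
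		\lim_{\varepsilon \to 0} \frac{H_{\varepsilon}(A_K^{\Omega})}{(\log \varepsilon^{-1})^{n+1}} = \frac{2}{(n+1)!} \int_K (dd^c u_K)^n.
	\end{equation}

	b) Let $\Omega$ be relatively compact in a Stein manifold $X$, and let $A$ consist of the restrictions of holomorphic functions on $X$.
	Then (\ref{eq_main}) gives the exact asymptotics of the entropy for which two-sided bounds were obtained in \cite[Theorem 8.2]{Fin}.

	c) For those pluripolar $K$ with $u_K \equiv 0$, the theorem says only that the entropy is of order smaller than $(\log \varepsilon^{-1})^{r+1}$.
\end{rem}

We now compare Theorem \ref{thm_main} with earlier results.
For hyperconvex $\Omega$, that is, one carrying a continuous negative psh exhaustion function, the \textit{relative capacity} of Bedford-Taylor \cite{BT} is
\begin{equation}\label{eq_cap}
	C(K, \Omega) := \sup \Big\{ \int_K (dd^c v)^n : v \text{ is psh on } \Omega,\ -1 \leq v \leq 0 \Big\}.
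\end{equation}
As in \cite{Fin}, we extend it to Stein manifolds by taking the decreasing limit along an exhaustion by hyperconvex domains.
The answer predicted for sufficiently regular pairs, by Kolmogorov for $n = 1$ and by Zakharyuta in general, is
\begin{equation}\label{eq_kz}
	\lim_{\varepsilon \to 0} \frac{H_{\varepsilon}(A_K^{\Omega})}{(\log \varepsilon^{-1})^{n+1}} = \frac{2\, C(K, \Omega)}{(n+1)!}.
\end{equation}
After work of Babenko, Erokhin, Levin-Tikhomirov and others, surveyed in \cite{ZakSurvey}, Widom \cite{Widom} proved (\ref{eq_kz}) for plane domains whose complement is non-polar and has countably many components.

In higher dimensions, (\ref{eq_kz}) is known for \textit{strictly hyperconvex} domains.
These are the domains of the form $\{ \rho < 0 \}$, where $\rho : \Omega' \to ]-\infty, 1[$ is a continuous psh exhaustion function of a neighborhood $\Omega'$ of the closure.
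In $\comp^n$, the result is due to Zakharyuta \cite{ZakPot} and Nivoche \cite{Niv} under regularity assumptions on $K$, and to Bandtlow-Nivoche \cite{BN} for non-pluripolar $K$.
Finski \cite{Fin} extended it to Stein manifolds.
For an arbitrary domain $\Omega$ in a Stein manifold and non-pluripolar $K$, he deduced in \cite[Theorem 1.1]{Fin} that all limit points of the ratio in (\ref{eq_kz}) lie in the interval
\begin{equation}\label{eq_fin}
	\Big[ \frac{2\, \underline{C}(K, \Omega)}{(n+1)!},\ \frac{2\, C(K, \widehat{\Omega})}{(n+1)!} \Big].
\end{equation}
Here $\widehat{\Omega}$ is the envelope of holomorphy, and $\underline{C}(K, \Omega)$ is the supremum of $C(K, \Omega')$ over hyperconvex Stein manifolds $\Omega' \Supset \Omega$, or zero if there are none.

The bounds (\ref{eq_fin}) leave open both the existence and the value of the limit, and Theorem \ref{thm_main} settles both.
The limit can lie strictly inside (\ref{eq_fin}), see Example \ref{ex_myr}.
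Nor can one compute it by replacing $\widehat{\Omega}$ with the largest domain to which all \emph{bounded} holomorphic functions extend, see Example \ref{ex_plane}.

The proofs of (\ref{eq_kz}) in \cite{BN, Fin} obtain bounded holomorphic functions by restriction from a larger domain.
On a general manifold there is no such supply, so we use only the functions in (\ref{eq_gamma}) and polynomials in them.
We first reduce the problem to the asymptotics of the \textit{counting function}
\begin{equation}\label{eq_count}
	N_K(t) := \sup \big\{ \dim E : E \subset A \text{ is a subspace on which } \|\cdot\|_{\Omega} \leq e^t \|\cdot\|_K \big\}.
\end{equation}
To bound $N_K$ from below, we approximate $u_K$ by multiples of $\log |F|$, where $F$ is a vector of functions from $A$.
We then compare the first two traces of an operator built from polynomials in $F$.
This device goes back to Landau \cite{Landau} and Lindholm \cite{Lind}, and it was applied to weighted Bergman kernels in \cite{BN}.
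Our kernel is explicit, and no $\overline{\partial}$-equation has to be solved.
To bound $N_K$ from above, we observe that, for a weight close to $u_K$, every subspace in (\ref{eq_count}) concentrates near $K$.
Its dimension is then controlled by a local holomorphic Morse inequality, as in Berman \cite{Berman}.
The two bounds read
\begin{equation}\label{eq_chain}
	\mu_K(Y) \leq \liminf_{t \to \infty} \frac{r!\, N_K(t)}{t^r} \leq \limsup_{t \to \infty} \frac{r!\, N_K(t)}{t^r} \leq \mu_K(\pi(K \setminus Z)).
\end{equation}
The statement on the carrier of $\mu_K$ is thus a consequence of counting dimensions.
It usually comes from balayage, which does not obviously preserve the class of functions in (\ref{eq_gamma}).

Envelopes built from holomorphic functions go back to Siciak and Zakharyuta.
In projective geometry, Hisamoto \cite{His} and Finski \cite{FinKI} computed the growth of graded linear series through such envelopes.
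Theorem \ref{thm_main} is a counterpart of their formulas, in which the rank plays the part of the Kodaira-Iitaka dimension.

Our second result decides when the classical formula is true.

\begin{thm}\label{thm_crit}
	Let $\Omega$ be a connected hyperconvex Stein manifold whose points are separated by $H^{\infty}(\Omega)$, for instance a bounded hyperconvex domain in $\comp^n$.
	The following are equivalent.

	1) Formula (\ref{eq_kz}) holds for one non-pluripolar compact set $K \subset \Omega$.

	2) Formula (\ref{eq_kz}) holds for every compact set $K \subset \Omega$.

	3) There is a family of functions $f_j \in H^{\infty}(\Omega)$ and numbers $a_j > 0$ such that $(\sup_j a_j \log |f_j|)^*$ is a negative exhaustion function of $\Omega$.
\end{thm}

\begin{cor}\label{cor_classes}
	Formula (\ref{eq_kz}) holds for every compact subset of $\Omega$ in each of the following cases.

	a) $\Omega$ is a bounded pseudoconvex domain in $\comp^n$ with $\mathscr{C}^{\infty}$ boundary.

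	b) $\Omega$ is a relatively compact domain in a Stein manifold, and the balls of its Carath\'eodory distance are relatively compact in $\Omega$.

	c) $\Omega$ is a strictly hyperconvex domain in a Stein manifold.
\end{cor}

Case c) is the theorem of \cite{Fin}; we include it to show how it follows from ours.
Case a) covers the worm domains of Diederich-Forn\ae ss \cite{DFWorm} without a Stein neighborhood basis, which are not strictly hyperconvex in $\comp^2$.

The plan of the article is the following.
Section \ref{sect_count} expresses the entropy and the widths through $N_K$, and Section \ref{sect_geom} constructs $Y$.
The two bounds in (\ref{eq_chain}) are proved in Sections \ref{sect_lower} and \ref{sect_upper}, and Theorem \ref{thm_main} in Section \ref{sect_proof}.
Section \ref{sect_cap} contains the proof of Theorem \ref{thm_crit}, and Section \ref{sect_range} that of Corollary \ref{cor_classes}, together with the examples.

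\medskip
\textbf{Notation.}
Manifolds are second countable, and pluripolar means locally pluripolar.
We write $\|f\|_S := \sup_S |f|$.
A negative exhaustion function is a function $\rho : \Omega \to [-\infty, 0[$ with $\{\rho < c\} \Subset \Omega$ for all $c < 0$.
As in \cite{Fin}, $dd^c = \frac{\sqrt{-1}}{\pi} \partial \overline{\partial}$, so that for $t > 0$,
\begin{equation}\label{eq_gauss}
	\int_{\comp^r} e^{-2t|z|^2} \frac{(dd^c |z|^2)^r}{r!} = t^{-r}.
\end{equation}
We use the following results of \cite{BT} without further mention.
For locally bounded psh functions $v_i$, the currents $dd^c v_1 \wedge \cdots \wedge dd^c v_k$ put no mass on pluripolar sets.
They converge weakly when the potentials converge uniformly, or monotonically almost everywhere, to locally bounded psh functions.
A bounded supremum of psh functions differs from its regularization only on a pluripolar set.
Recall also that under weak convergence of positive measures, the mass is lower semicontinuous on open sets and upper semicontinuous on compact sets.

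\section{Metric entropy and the counting function}\label{sect_count}

In this section we show that the function (\ref{eq_count}) determines the entropy and the widths.
Comparisons of this kind are classical, see \cite{ZakSurvey} and \cite[\S 2]{Fin}.
Note that $N_K$ is non-decreasing and vanishes for $t < 0$.

\begin{prop}\label{prop_count}
	The function $N_K$ is finite.
	There is $C > 0$ such that for all large $t$ and $\varepsilon := e^{-t}$,
	\begin{equation}\label{eq_entr_count}
		2 \int_0^{t - C \log t} N_K(s)\, ds \leq H_{\varepsilon}(A_K) \leq 2 \int_0^{t + C \log t} N_K(s)\, ds.
	\end{equation}
	Moreover, $d_m(A_K) \geq e^{-t}$ if $m < N_K(t)$, and $d_m(A_K) \leq e^{-t}$ if $m \geq N_K(t + C \log t)$.
\end{prop}

The proof uses an approximate singular value decomposition.

\begin{lem}\label{lem_svd}
	For every $t \geq 1$, there are $d = O(t^n)$, functions $e_1, \ldots, e_d \in A$, linear forms $\ell_1, \ldots, \ell_d$ on $A$ and $\lambda_1, \ldots, \lambda_d \in ]-\infty, +\infty]$ such that, with $D := 3d$, for all $f \in A$ and $c \in \comp^d$,
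	\begin{gather}
		|\ell_i(f)| \leq D \|f\|_{\Omega}, \qquad \Big\| f - \sum \ell_i(f) e_i \Big\|_K \leq D e^{-2t} \|f\|_{\Omega}, \label{eq_svd1}
		\\
		\Big\| \sum c_i e_i \Big\|_{\Omega} \leq D \max |c_i|, \label{eq_svd2}
		\\
		D^{-1} \max |c_i| e^{-\lambda_i} \leq \Big\| \sum c_i e_i \Big\|_K \leq D \max |c_i| e^{-\lambda_i}. \label{eq_svd3}
	\end{gather}
\end{lem}

\begin{proof}
	Fix finitely many coordinate balls such that the concentric balls of half the radius cover $K$.
	Let $A' \subset A$ consist of the functions vanishing to order at least $3t$ at all the centers.
	It is a closed subspace of codimension $d = O(t^n)$.
	By the Schwarz lemma, $\|f\|_K \leq 2^{-3t} \|f\|_{\Omega} \leq e^{-2t} \|f\|_{\Omega}$ for $f \in A'$.
	Lift an Auerbach basis of $A/A'$ to functions of norm at most $2$, and let $V$ be their span.
	The projection $\Pi : A \to V$ along $A'$ has norm at most $2d$.

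	By John's theorem, there are a Hermitian norm $|\cdot|_0$ and a Hermitian seminorm $|\cdot|_1$ on $V$ with
	\[
		|\cdot|_0 \leq \|\cdot\|_{\Omega} \leq \sqrt{2d}\, |\cdot|_0, \qquad |\cdot|_1 \leq \|\cdot\|_K \leq \sqrt{2d}\, |\cdot|_1.
	\]
	Take a basis $e_i$ which is orthonormal for $|\cdot|_0$ and orthogonal for $|\cdot|_1$.
	Define $\lambda_i$ and $\ell_i$ by $|e_i|_1 = e^{-\lambda_i}$ and $\Pi f = \sum \ell_i(f) e_i$.
	The estimates follow, since $f - \Pi f \in A'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_count}]
	Put $b := \log(8D^2) = O(\log t)$ and $M(s) := \#\{ i : \lambda_i \leq s \}$.
	For $s \leq 2t$, (\ref{eq_svd1}) and (\ref{eq_svd3}) give
	\begin{equation}\label{eq_trunc}
		\Big\| f - \sum_{\lambda_i \leq s} \ell_i(f) e_i \Big\|_K \leq \frac{1}{4} e^{b - s} \|f\|_{\Omega}.
	\end{equation}
	Hence a subspace competing for $N_K(s - b)$ meets trivially the common kernel of the $\ell_i$ with $\lambda_i \leq s$.
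	On the other hand, the span of the corresponding $e_i$ competes for $N_K(s + b)$.
	Thus
	\begin{equation}\label{eq_mn}
		N_K(s - b) \leq M(s) \leq N_K(s + b) \qquad \text{for } s \leq 2t,
	\end{equation}
	and in particular $N_K$ is finite.
	From now on, $t$ is so large that $b + 1 \leq t$.

	For each $i$ with $\lambda_i \leq t + b$, choose an $\varepsilon e^{\lambda_i}/(2D)$-net of the disc of radius $D$ in $\comp$ with at most $(1 + 4D^2 e^{t - \lambda_i})^2 \leq e^{2(t + b + 1 - \lambda_i)}$ points.
	By (\ref{eq_svd3}) and (\ref{eq_trunc}), the sums $\sum c_i e_i$ with coefficients in these nets approximate every element of $A_K$ within $3\varepsilon/4$.

	For each $i$ with $\lambda_i \leq t - b$, choose a $3D \varepsilon e^{\lambda_i}$-separated subset of the disc of radius $1/D$ with at least $e^{2(t - b - \lambda_i)}$ points.
	By (\ref{eq_svd2}) and (\ref{eq_svd3}), the corresponding sums form a $3\varepsilon$-separated subset of $A_K$.
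	The two constructions give
	\[
		2 \int_{-\infty}^{t - b} M(s)\, ds \leq H_{\varepsilon}(A_K) \leq 2 \int_{-\infty}^{t + b + 1} M(s)\, ds,
	\]
	and (\ref{eq_entr_count}) follows from (\ref{eq_mn}).

	If $m \geq N_K(t + 2b) \geq M(t + b)$, then $d_m(A_K) \leq e^{-t}$ by (\ref{eq_trunc}).
	If $m < N_K(t)$, then $A_K$ contains the ball of radius $e^{-t}$ of an $(m+1)$-dimensional subspace of $\mathscr{C}(K)$.
	The $m$-th width of such a ball equals its radius, see \cite[Chapter II]{Pinkus}.
\end{proof}

\section{Geometry of algebras of bounded holomorphic functions}\label{sect_geom}

Here we construct the manifold $Y$ and record what we need about the fibers of $\pi$.
For Riemann surfaces, a construction of this type is due to Royden \cite{Royden}.

\begin{prop}\label{prop_red}
	There are a connected complex manifold $Y$ of dimension $r$ and a surjective holomorphic submersion $\pi : \Omega \setminus Z \to Y$, unique up to isomorphism, with the following properties.

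	1) Each $f \in A$ is the pull-back of a holomorphic function on $Y$, again denoted by $f$, and these functions provide local coordinates at every point of $Y$.

	2) There is a pluripolar set $\Sigma \subset Y$ such that $A$ separates the points of $Y \setminus \Sigma$.
\end{prop}

\begin{proof}
	Call an open set $U \subset \Omega \setminus Z$ a \textit{box} for $F \in A^r$ if $F$ is the first component of a biholomorphism from $U$ onto the product of a ball in $\comp^r$ and a ball in $\comp^{n-r}$.
	By the maximality of $r$, every $f \in A$ equals $f_U \circ F$ on $U$, for a unique holomorphic function $f_U$ on $F(U)$.
	Any two points of $\Omega \setminus Z$ lie in boxes for one and the same $F$: take a generic linear combination of two tuples, each submersive at one of the points.

	Write $x \approx x'$ if there are $F \in A^r$ and boxes $U \ni x$, $U' \ni x'$ for $F$ such that $F(x) = F(x')$ and $f_U = f_{U'}$ on $F(U) \cap F(U')$ for all $f \in A$.
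	By the identity theorem, this does not depend on the boxes.
	If it holds for $F$, it holds for any $G \in A^r$ submersive at $x$, because near both points $G = G_U \circ F$, with $G_U$ locally biholomorphic.
	So $\approx$ is an equivalence relation.
	Let $\pi : \Omega \setminus Z \to Y$ be the topological quotient.

	If $x \approx x'$, then each point near $x'$ is equivalent to a point near $x$, so $\pi$ is open.
	The graph of $\approx$ is closed.
	Indeed, let $x_i \approx x'_i$ converge to $x$, $x'$, and take boxes $U \ni x$, $U' \ni x'$ for a common $F$.
	Then $F(x) = F(x')$, and for large $i$ the functions $f_U$ and $f_{U'}$ agree near $F(x_i)$, hence on $F(U) \cap F(U')$.
	It follows that $Y$ is Hausdorff, connected and second countable.
	For a box $U$, the map $F$ induces a homeomorphism $\pi(U) \to F(U)$.
	The transition maps between these charts have the form $G_U$ and are holomorphic.
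	This proves 1).

	Suppose that $A$ does not separate two distinct points $\pi(x)$, $\pi(x')$.
	Take boxes $U \ni x$, $U' \ni x'$ with $F(U) = F(U')$, and $f \in A$ with $f_U \neq f_{U'}$.
	Every non-separated pair in $\pi(U) \times \pi(U')$ has its first entry in the hypersurface $\{ (f_U - f_{U'}) \circ F = 0 \}$ of $\pi(U)$.
	Countably many such products cover all non-separated pairs of distinct points, which gives 2).

	Finally, let $\pi'$ be another submersion with both properties.
	By 1), $\pi'(x) = \pi'(x')$ implies $x \approx x'$.
	If $x \approx x'$ and $\pi'(x) \neq \pi'(x')$, there is a biholomorphism between disjoint neighborhoods of these two points which preserves every $f \in A$, contrary to 2).
	So $\pi'$ and $\pi$ have the same fibers.
\end{proof}

As $Z$ is nowhere dense, $\|f\|_Y = \|f\|_{\Omega}$ for $f \in A$.
The function $\gamma_K$ descends to $Y$, and since $\pi$ is open, its regularization on $Y$ pulls back to $u_K$.
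Constant functions show that $\gamma_K \geq -1$, with equality on $K$.
By the maximum principle, either $u_K \equiv 0$ or $u_K < 0$ everywhere.
For $f \in A$ and $t, M > 0$, definition (\ref{eq_gamma}) gives
\begin{equation}\label{eq_two_const}
	\|f\|_{\Omega} \leq M \ \text{ and } \ \|f\|_K \leq e^{-t} M \quad \Longrightarrow \quad |f| \leq M e^{t u_K}.
\end{equation}

For $S \subset \Omega$, let $\sat(S)$ be the set of $x \in \Omega$ for which there is $x' \in S$ with $f(x) = f(x')$ for all $f \in A$.
It is closed when $S$ is compact.
If compact sets $S_j$ decrease to $S$, then $\sat(S_j)$ decrease to $\sat(S)$.

\begin{lem}\label{lem_fibers}
	a) The set $\sat(Z)$ is pluripolar.

	b) Let $\omega$ be a Hermitian form on $\Omega$, and let $B$ be a compact neighborhood of a compact set $K'$.
	There is $c > 0$ such that $\int_{B \cap \pi^{-1}(y)} \omega^{n-r} \geq c$ for all $y \in \pi(K' \setminus Z)$.
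	For $r = n$, the integral is the number of points.
\end{lem}

\begin{proof}
	a) Take $F \in A^r$ of generic rank $r$.
	The set $Z$ is a countable union of locally closed submanifolds on each of which the restriction of $F$ has constant rank, necessarily smaller than $r$.
	So $F(Z)$ lies in a countable union of locally closed submanifolds of $\comp^r$ of positive codimension.
	Their preimages under $F$ are locally analytic sets with empty interior, and they cover $\sat(Z)$.

	b) Let $x \in K' \setminus Z$.
	The analytic set $\sat(\{x\})$ meets any box, if at all, in a single fiber of the corresponding $F$.
	Outside $Z$, it is therefore a submanifold of dimension $n - r$ on which $\pi$ is locally constant.
	Let $\Gamma$ be its irreducible component through $x$.
	Then $\Gamma \setminus Z$ is connected, hence contained in $\pi^{-1}(\pi(x))$, and it has full volume in $\Gamma$.
	By Lelong's inequality, the volume of $\Gamma$ in a coordinate ball of fixed small radius around $x$ is bounded below by a positive constant independent of $x \in K' \setminus Z$.
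\end{proof}

\section{Lower bound through Fubini-Study kernels}\label{sect_lower}

This section is devoted to the first inequality in (\ref{eq_chain}).

\begin{prop}\label{prop_lower}
	We have $\liminf_{t \to \infty} r!\, N_K(t)/t^r \geq \mu_K(Y)$.
\end{prop}

The required subspaces come from the following lemma.

\begin{lem}\label{lem_kernel}
	Let $O$ be an $r$-dimensional complex manifold, and let $F : O \to \comp^{m+1} \setminus \{0\}$ be a holomorphic map inducing an injective immersion $O \to \mathbb{P}^m$.
	Let $S \subset O$ be compact, and put $\sigma := (dd^c \log |F|)^r/r!$.
	For large $k$, there are spaces $\mathcal{P}_k$ of homogeneous polynomials of degree $k$ on $\comp^{m+1}$ such that $\dim \mathcal{P}_k \geq (1 - o(1))\, k^r \sigma(S)$ and
	\begin{equation}\label{eq_kernel}
		\sup_{|\zeta| = 1} |P(\zeta)| \leq k^{m+1} \sup_S \frac{|P(F)|}{|F|^k} \qquad \text{for all } P \in \mathcal{P}_k.
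	\end{equation}
\end{lem}

\begin{proof}
	We may assume that $\sigma(S) > 0$.
	Give the homogeneous polynomials of degree $k$ the inner product with reproducing kernel $\langle \zeta, \xi \rangle^k$, so that $|P(\zeta)| \leq \|P\| \cdot |\zeta|^k$.
	Let $R$ be the operator $P \mapsto P(F)/|F|^k$ with values in $L^2(S, \sigma)$.
	Then $RR^*$ has integral kernel $G^k$, where
	\[
		G(x, y) := \frac{\langle F(x), F(y) \rangle}{|F(x)| \cdot |F(y)|}.
	\]
	Consequently, $\operatorname{tr}(R^*R) = \sigma(S)$ and $\operatorname{tr}((R^*R)^2) = \iint_{S \times S} |G|^{2k}\, d\sigma\, d\sigma$.

	By injectivity, $|G| < 1$ off the diagonal.
	Fix $x \in S$ and coordinates $z$ centered at $x$ in which $dd^c \log |F| = dd^c |z|^2$ at $x$.
	After a unitary transformation, $F$ is proportional near $x$ to $(1, \widetilde{F})$ with $\widetilde{F}(x) = 0$.
	Hence
	\[
		-\log |G(x, z)| = \tfrac{1}{2} \log (1 + |\widetilde{F}(z)|^2) = |z|^2 + O(|z|^3).
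	\]
	The coordinates can be chosen so that this is uniform in $x \in S$.
	Laplace's method and (\ref{eq_gauss}) then give $\operatorname{tr}((R^*R)^2) \leq (1 + o(1))\, k^{-r} \sigma(S)$.

	Let $\mathcal{P}_k$ be the sum of the eigenspaces of $R^*R$ with eigenvalue at least $(k+1)^{-m-1}$.
	Then (\ref{eq_kernel}) holds for large $k$.
	There are at most $(k+1)^m$ eigenvalues in all, so the remaining ones add up to at most $1/(k+1)$.
	By the Cauchy-Schwarz inequality, for large $k$,
	\[
		\Big( \sigma(S) - \frac{1}{k+1} \Big)^2 \leq \dim \mathcal{P}_k \cdot \operatorname{tr}((R^*R)^2),
	\]
	which gives the bound on the dimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_lower}]
	We work on $Y$ and write $\gamma$, $u$, $\mu$ for $\gamma_K$, $u_K$, $\mu_K$.
	If $u \equiv 0$ there is nothing to prove, so assume that $u < 0$.
	By inner regularity, it suffices to bound the lower limit by $\mu(S)$, where $S$ is a compact set disjoint from the pluripolar set $\Sigma \cup \{ \gamma < u \}$.
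	Fix such an $S$, a number $a > 0$ with $u < -a$ on $S$, and $\delta > 0$.

	Finitely many functions from $A$ give an immersion near $S$.
	They separate the pairs of distinct points in a neighborhood of the diagonal of $S \times S$.
	By compactness, finitely many more separate the other pairs.
	We get $h \in A^q$ which is immersive and injective on $S$, hence on an open neighborhood $O$ of $S$.

	The supremum (\ref{eq_gamma}) does not change if $t$ is required to be rational, or, after taking powers of $f$, to be an integer.
	By Lindel\"of's property, countably many competitors $(g_j, t_j)$ with integer $t_j$ suffice.
	Thus the continuous psh functions
	\[
		w_l := \max \Big\{ -1,\ \frac{1}{t_1} \log |g_1|,\ \ldots,\ \frac{1}{t_l} \log |g_l| \Big\}
	\]
	increase to $\gamma$.
	The open sets $\{ w_l > u - \delta \}$ increase and cover $S$.
	After shrinking $O$, we may assume that $u < -a$ and $w_l > u - \delta$ on $O$ for all large $l$.
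	Since $(dd^c w_l)^r \to \mu$ weakly, we can fix such an $l$ with $\int_O (dd^c w_l)^r > \mu(S) - \delta$.

	For $p$ divisible by $t_1, \ldots, t_l$, put
	\[
		F := \big( e^{-p},\ e^{-p} h,\ g_1^{p/t_1},\ \ldots,\ g_l^{p/t_l} \big) \in A^{m+1}, \qquad v := \frac{1}{p} \log |F|,
	\]
	where $m := q + l$.
	The map $F$ induces an injective immersion $O \to \mathbb{P}^m$.
	As $h$ is bounded, $w_l \leq v \leq w_l + O(1/p)$ on the whole of $Y$.
	We can therefore fix a large $p$, and then a compact set $S' \subset O$, such that
	\begin{equation}\label{eq_v}
		v \leq \delta \ \text{ on } Y, \qquad v > u - \delta \ \text{ on } S', \qquad \int_{S'} (dd^c v)^r > \mu(S) - \delta.
	\end{equation}

	Apply Lemma \ref{lem_kernel} to $F$ and $S'$, and put $t := pk$.
	Let $P \in \mathcal{P}_k$ satisfy $\sup_{|\zeta| = 1} |P(\zeta)| = 1$, and let $f := P(F) \in A$.
	Then $|f| \leq |F|^k = e^{tv}$, so $\|f\|_{\Omega} \leq e^{t\delta}$.
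	If $k$ is large enough, independently of $P$, then (\ref{eq_kernel}) and (\ref{eq_v}) give a point $x \in S'$ with
	\begin{equation}\label{eq_large}
		|f(x)| \geq k^{-m-1} e^{t v(x)} \geq e^{t(u(x) - 2\delta)}.
	\end{equation}
	In particular, $P \mapsto P(F)$ is injective on $\mathcal{P}_k$.
	Put $s := (1 + 4\delta/a)\, t$.
	If we had $\|f\|_K \leq e^{-s} \|f\|_{\Omega}$, then (\ref{eq_two_const}) would give
	\[
		|f(x)| \leq e^{t\delta + s u(x)} \leq e^{t(u(x) - 3\delta)},
	\]
	contradicting (\ref{eq_large}).
	So the image of $\mathcal{P}_k$ in $A$ competes for $N_K(s)$, and
	\[
		r!\, N_K\big( (1 + 4\delta/a)\, pk \big) \geq (1 - o(1))\, (pk)^r (\mu(S) - \delta) \qquad \text{as } k \to \infty.
	\]
	Since $N_K$ is non-decreasing, the lower limit in the proposition is at least $(1 + 4\delta/a)^{-r} (\mu(S) - \delta)$.
	It remains to let $\delta \to 0$.
\end{proof}

\section{Upper bound through Bergman functions}\label{sect_upper}

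We turn to the last inequality in (\ref{eq_chain}).

\begin{prop}\label{prop_upper}
	The quantity $\limsup_{t \to \infty} r!\, N_K(t)/t^r$ is finite and at most $\mu_K(\pi(K \setminus Z))$.
\end{prop}

We first prove it for well-behaved compact sets, and then approximate.
We rely on the following regularization theorem, and on a form of the local holomorphic Morse inequality, cf. \cite{Berman}.

\begin{thm}[{B\l ocki-Ko\l odziej \cite[Theorem 2]{BK}}]\label{thm_bk}
	Let $u$ be a bounded psh function on a complex manifold with a Hermitian form $\omega$.
	On any relatively compact open subset, $u$ is the decreasing limit of smooth functions $v_j$ with $dd^c v_j \geq -\epsilon_j \omega$, where $\epsilon_j \to 0$.
\end{thm}

\begin{lem}\label{lem_morse}
	Let $\phi$ be a smooth real function and $\theta$ a Hermitian form on an $r$-dimensional complex manifold $W$, with $dd^c \phi \leq \theta$.
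	As $t \to \infty$, uniformly in holomorphic functions $f$ on $W$ and in $x$ from a fixed compact subset of $W$,
	\[
		|f(x)|^2 e^{-2t\phi(x)} \leq (1 + o(1))\, t^r \int_W |f|^2 e^{-2t\phi}\, \frac{\theta^r}{r!}.
	\]
\end{lem}

\begin{proof}
	Take coordinates $z$ centered at $x$ with $\theta = dd^c |z|^2$ at $x$.
	By Taylor's formula, $\phi \leq \operatorname{Re} q + |z|^2 + O(|z|^3)$, where $q$ is a holomorphic polynomial with $q(0) = \phi(x)$.
	On the ball $\{ |z| \leq t^{-2/5} \}$, we have $t|z|^3 = o(1)$ and $\theta^r = (1 + o(1)) (dd^c |z|^2)^r$, uniformly in $x$.
	Now apply the sub-mean value inequality to $|f e^{-tq}|^2$ on this ball, with the radial weight $e^{-2t|z|^2}$, and use (\ref{eq_gauss}).
\end{proof}

\begin{lem}\label{lem_upper_reg}
	Let $L \subset \Omega \setminus Z$ be a compact set such that $u_L = -1$ on $L$.
	Then
	\[
		\limsup_{t \to \infty} \frac{r!\, N_L(t)}{t^r} \leq \mu_L(\pi(L)).
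	\]
\end{lem}

\begin{proof}
	We work on $Y$ and write $u := u_L$.
	Let $E$ be a subspace competing for $N_L(t)$.
	By (\ref{eq_two_const}) with $M = e^t \|f\|_L$,
	\begin{equation}\label{eq_bw}
		|f| \leq \|f\|_L \cdot e^{t(1 + u)} \qquad \text{for all } f \in E.
	\end{equation}
	Fix open sets with $\pi(L) \subset W' \Subset W \Subset Y$, and a smooth function $\chi : Y \to [0, 1]$ equal to $0$ on $\pi(L)$ and to $1$ outside $W'$.
	Choose a Hermitian form $\omega \geq dd^c \chi$ on $Y$, and $\delta > 0$.
	Let $v_j$ be given by Theorem \ref{thm_bk} near $\overline{W}$.
	For large $j$, we have $\epsilon_j < \delta$ and, by Dini's theorem, $v_j \leq -1 + \delta$ on $\pi(L)$.
	Fix such a $j$ and put
	\[
		\phi := 1 + v_j + 2\delta\chi, \qquad \theta := dd^c v_j + 2\delta\omega, \qquad \|f\|_t^2 := \int_W |f|^2 e^{-2t\phi}\, \frac{\theta^r}{r!}.
	\]
	The form $\theta$ is positive and $dd^c \phi \leq \theta$, so Lemma \ref{lem_morse} applies.

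	For an orthonormal basis $f_i$ of $(E, \|\cdot\|_t)$, consider the Bergman function
	\[
		\beta := \sum |f_i|^2 e^{-2t\phi} = \sup \big\{ |f|^2 e^{-2t\phi} : f \in E,\ \|f\|_t \leq 1 \big\}.
	\]
	By Lemma \ref{lem_morse}, $\beta \leq (1 + o(1))\, t^r$ on $\overline{W'}$, uniformly in $E$.
	Since $\phi \leq \delta$ on $\pi(L)$, the same lemma gives $\|f\|_L^2 \leq 2t^r e^{2t\delta} \|f\|_t^2$ for large $t$.
	On $W \setminus W'$, we have $\phi \geq 1 + u + 2\delta$, so (\ref{eq_bw}) yields $\beta \leq 2t^r e^{-2t\delta}$ there.
	Hence
	\[
		\dim E = \int_W \beta\, \frac{\theta^r}{r!} \leq (1 + o(1))\, t^r \int_W \frac{\theta^r}{r!}.
	\]
	The upper limit in the statement is therefore at most $\int_W (dd^c v_j + 2\delta\omega)^r$.
	Letting $j \to \infty$, we bound it by $\int_{\overline{W}} (dd^c u + 2\delta\omega)^r$.
	We conclude by letting $\delta \to 0$ and then shrinking $\overline{W}$ to $\pi(L)$.
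\end{proof}

Fix compact neighborhoods $K_j$ of $K$ with $K_{j+1} \subset \operatorname{int} K_j$ and $\bigcap K_j = K$.

\begin{lem}\label{lem_appr}
	There are compact sets $L_j \subset K_j \setminus Z$ such that $N_K \leq N_{L_j}$, $u_{L_j} = -1$ on $L_j$, and the functions $u_{L_j}$ increase to $u_K$ almost everywhere.
\end{lem}

\begin{proof}
	At each point of $K_{j+1}$, choose centered coordinates whose last axis is not contained in $Z$.
	There is then a small polydisc $\Delta' \times \Delta \Subset \operatorname{int} K_j$ around this point, with $\Delta \subset \comp$, such that $\overline{\Delta'} \times \partial \Delta$ avoids $Z$.
	Finitely many of these polydiscs cover $K_{j+1}$.
	Let $L_j \subset K_j \setminus Z$ be a finite union of closed coordinate balls covering the corresponding sets $\overline{\Delta'} \times \partial \Delta$.
	By the maximum principle,
	\[
		\|f\|_{K_{j+1}} \leq \|f\|_{L_j} \leq \|f\|_{K_j} \qquad \text{for all } f \in A.
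	\]
	Hence $N_K \leq N_{L_j}$ and $\gamma_{K_j} \leq \gamma_{L_j} \leq \gamma_{K_{j+1}}$.
	If $\|f\|_K \leq e^{-t}$ and $t' < t$, then $\|f\|_{K_j} \leq e^{-t'}$ for large $j$.
	So $\gamma_{L_j}$ increases to $\gamma_K$ pointwise, which gives the convergence.
	Finally, $u_{L_j} = -1$ in the interior of each of the balls, and also on its boundary, since a ball is not thin at its boundary points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_upper}]
	Write $\mu_j := \mu_{L_j}$.
	By Lemmas \ref{lem_upper_reg} and \ref{lem_appr}, the upper limit in question is at most $\mu_j(\pi(L_j)) < +\infty$ for every $j$.
	Moreover, $\mu_j \to \mu_K$ weakly on $Y$.
	The sets $\pi(L_j)$ need not stay in a compact part of $Y$, so we have to show that no mass is lost near $Z$.

	Fix a Hermitian form $\omega$ on $\Omega$.
	The measures $\nu_j := (dd^c u_{L_j})^r \wedge \omega^{n-r}$ converge weakly on $\Omega$ to $\nu := (dd^c u_K)^r \wedge \omega^{n-r}$.
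	For every Borel set $S \subset \Omega \setminus Z$, we have
	\begin{equation}\label{eq_fubini}
		\nu_j(S) = \int_Y \Big( \int_{S \cap \pi^{-1}(y)} \omega^{n-r} \Big)\, d\mu_j(y).
	\end{equation}
	Indeed, this identity between measures is local.
	It is Fubini's theorem for smooth potentials, and it follows in general by regularizing the potential in a chart of $Y$.

	Let $B$ be a compact neighborhood of $K_1$, and let $c$ be given by Lemma \ref{lem_fibers} for $K' = K_1$.
	Let $O$ be an open set containing $K \cap Z$, with $\overline{O} \subset K_1$.
	For $y \in \pi(\overline{O} \setminus Z)$, the fiber $\pi^{-1}(y)$ lies in $\sat(\overline{O})$.
	So (\ref{eq_fubini}) gives
	\[
		c \cdot \mu_j(\pi(\overline{O} \setminus Z)) \leq \nu_j(B \cap \sat(\overline{O})).
	\]
	For large $i$, the compact set $K_i \setminus O$ avoids $Z$.
	For $j \geq i$, we have $\pi(L_j) \subset \pi(K_i \setminus O) \cup \pi(\overline{O} \setminus Z)$.
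	As the sets $\pi(K_i \setminus O)$ and $B \cap \sat(\overline{O})$ are compact, we obtain
	\[
		\limsup_{j \to \infty} \mu_j(\pi(L_j)) \leq \mu_K(\pi(K_i \setminus O)) + c^{-1} \nu(B \cap \sat(\overline{O})).
	\]
	As $i \to \infty$, the first term on the right decreases to $\mu_K(\pi(K \setminus O)) \leq \mu_K(\pi(K \setminus Z))$.
	As $\overline{O}$ shrinks to $K \cap Z$, the second term decreases to $c^{-1} \nu(B \cap \sat(K \cap Z))$, which is zero by Lemma \ref{lem_fibers}.
\end{proof}

\section{Asymptotics of the entropy and of the widths}\label{sect_proof}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem \ref{thm_main}]
	Propositions \ref{prop_lower} and \ref{prop_upper} give (\ref{eq_chain}), with a finite upper limit.
	As $\pi(K \setminus Z) \subset Y$, all its terms are equal.
	So $\mu_K$ is finite, it is carried by $\pi(K \setminus Z)$, and
	\begin{equation}\label{eq_weyl}
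		N_K(t) = \frac{C_A(K)}{r!}\, t^r + o(t^r).
	\end{equation}
	Proposition \ref{prop_count} now yields (\ref{eq_main}), and also (\ref{eq_widths}) when $C_A(K) > 0$.

	If $u_K \equiv 0$, then $C_A(K) = 0$.
	Otherwise, take a small closed polydisc $Q \subset Y$ in local coordinates $F \in A^r$, and $a > 0$ with $u_K \leq -a$ on $Q$.
	By Cauchy's inequalities, there is $C > 0$ such that every polynomial $f$ in $F$ of degree at most $k$, $k \geq 1$, satisfies $\|f\|_{\Omega} \leq e^{Ck} \|f\|_Q$.
	If moreover $\|f\|_K \leq e^{-2Ck/a} \|f\|_{\Omega}$, then (\ref{eq_two_const}) gives $\|f\|_Q \leq e^{-2Ck} \|f\|_{\Omega}$, and so $f = 0$.
	Hence $N_K(2Ck/a) \geq k^r/r!$, and $C_A(K) > 0$ by (\ref{eq_weyl}).

	Finally, $u_K = \gamma_K = -1$ on $K$ outside a pluripolar set.
	So $u_K \not\equiv 0$ when $K$ is non-pluripolar.
\end{proof}

\section{Comparison with the relative capacity}\label{sect_cap}

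The purpose of this section is to prove Theorem \ref{thm_crit}.
Throughout, $\Omega$ is a connected Stein manifold whose points are separated by $A = H^{\infty}(\Omega)$.
By Theorem \ref{thm_main}, formula (\ref{eq_kz}) is equivalent to $C_b(K, \Omega) = C(K, \Omega)$, and
\begin{equation}\label{eq_cb}
	C_b(K, \Omega) = \int_{\Omega} (dd^c u_K)^n = \int_K (dd^c u_K)^n \leq C(K, \Omega).
\end{equation}
Both capacities vanish for pluripolar $K$, so we assume that $K$ is non-pluripolar.

Exhaust $\Omega$ by smoothly bounded strictly pseudoconvex domains $\Omega_i \supset K$.
Let $h_i$ be the regularized supremum of the negative psh functions on $\Omega_i$ which are at most $-1$ on $K$.
It tends to $0$ at $\partial \Omega_i$ and equals $-1$ on $K$ outside a pluripolar set.
The measure $(dd^c h_i)^n$ is supported on $K$ and has mass $C(K, \Omega_i)$, see \cite{BT}, \cite[\S 4.5, \S 4.6]{Klimek}.
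The functions $h_i$ decrease to a psh function $h_K$ with $u_K \leq h_K < 0$.
The measure $(dd^c h_K)^n$ is then supported on $K$ and has mass $C(K, \Omega)$.

The following criterion does not require hyperconvexity.

\begin{prop}\label{prop_rigid}
	We have $C_b(K, \Omega) = C(K, \Omega)$ if and only if $u_K = h_K$.
\end{prop}

We use two standard facts, whose short proofs we recall.

\begin{lem}\label{lem_std}
	Let $\phi$, $\psi$ be bounded psh functions on $\Omega_i$, and let $T = dd^c v_1 \wedge \cdots \wedge dd^c v_{n-1}$, where the $v_k$ are bounded psh functions on $\Omega_i$.

	a) If $\phi \leq \psi$, then $dd^c \phi \wedge T \leq dd^c \psi \wedge T$ on the set $\{ \phi = \psi \}$.

	b) If $\phi$ and $\psi$ are negative exhaustion functions, then $\int (-\phi)\, dd^c \psi \wedge T = \int (-\psi)\, dd^c \phi \wedge T$.
\end{lem}

\begin{proof}
	a) By locality in the plurifine topology \cite{BTFine}, the measure $dd^c \max\{ \phi + \epsilon, \psi \} \wedge T$ dominates the restriction of $dd^c \phi \wedge T$ to $\{ \phi = \psi \}$.
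	Let $\epsilon \to 0$.

	b) Put $\phi' := \max\{ \phi, -\epsilon \}$ and $\psi' := \max\{ \psi, -\eta \}$, with $\eta > 0$ so small that $\psi'$ is constant near the support of $\phi' - \phi$.
	Integration by parts with compact supports gives
	\[
		\int (\phi' - \phi)\, dd^c \psi \wedge T = \int (\psi' - \psi)\, dd^c (\phi - \phi') \wedge T \leq \int (-\psi)\, dd^c \phi \wedge T.
	\]
	Let $\epsilon \to 0$, and then exchange $\phi$ and $\psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rigid}]
	If $u_K = h_K$, the capacities agree by (\ref{eq_cb}).
	Conversely, assume that they agree, so that $\Delta_i := C(K, \Omega_i) - C_b(K, \Omega) \to 0$.
	Fix $i$.
	On $\Omega_i$, for $0 \leq j \leq n$, put
	\[
		w := \max\{ u_K, 2h_i \}, \qquad T_j := (dd^c w)^j \wedge (dd^c h_i)^{n-j}, \qquad I_j := \int_{\Omega_i \setminus K} (-h_i)\, T_j.
	\]
	We have $u_K \leq w \leq h_i$, and the three functions equal $-1$ on $K$ outside a pluripolar set.
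	By Lemma \ref{lem_std} a),
	\[
		C(K, \Omega_i) = T_0(K) \geq T_1(K) \geq \cdots \geq T_n(K) \geq \int_K (dd^c u_K)^n = C_b(K, \Omega).
	\]
	By Lemma \ref{lem_std} b) and the inequality $w \geq 2h_i$,
	\[
		T_{j+1}(K) + I_{j+1} = \int (-h_i)\, T_{j+1} = \int (-w)\, T_j \leq T_j(K) + 2 I_j.
	\]
	So $I_{j+1} \leq 2 I_j + \Delta_i$.
	As $I_0 = 0$, we get $I_n \leq 2^n \Delta_i$.

	Take $F \in A^n$ of generic rank $n$ with $|F| \leq 1$, and put $\psi := |F|^2 - 1$.
	For $\delta > 0$, consider $G := \{ w < h_i + \delta\psi - \delta \}$.
	On $G$ we have $2h_i \leq w < h_i - \delta$, so $h_i < -\delta$.
	In particular, $G \Subset \Omega_i$.
	Moreover, $G \cap K$ is pluripolar.
	The comparison principle \cite{BT} gives
	\[
		\delta^n \int_G (dd^c \psi)^n \leq \int_G T_n \leq \frac{I_n}{\delta} \leq \frac{2^n \Delta_i}{\delta}.
	\]
	The set $G$ contains $\{ u_K < h_K - 2\delta \} \cap \{ h_i < -2\delta \}$, which increases with $i$.
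	Letting $i \to \infty$, we see that $\{ u_K < h_K - 2\delta \} \cap \{ h_K < -2\delta \}$ is negligible for $(dd^c \psi)^n$.
	This measure has positive density almost everywhere, $h_K < 0$, and $\delta$ is arbitrary.
	Hence $u_K = h_K$ almost everywhere, and so everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_crit}]
	Clearly, 2) implies 1).
	If 1) holds for $K$, then $u_K = h_K$ by Proposition \ref{prop_rigid}.
	A large multiple of a negative psh exhaustion function of $\Omega$ competes for every $h_i$, and so lies below $h_K$.
	Thus $u_K$ is a negative exhaustion function, and by (\ref{eq_gamma}) it has the form required in 3).

	Assume now that $\rho = (\sup a_j \log |f_j|)^*$ is as in 3), and let $K$ be non-pluripolar.
	Choose $c > 0$ with $\rho \leq -c$ on $K$.
	Each $f_j$ competes in (\ref{eq_gamma}) with $t = c/a_j$, so $u_K \geq \rho/c$.
	Fix $\epsilon > 0$.
	For small $\eta > 0$, the set $G := \{ (1 + \epsilon) u_K < h_K - \eta \}$ is relatively compact in $\Omega$ and contains $K$.
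	By the comparison principle and (\ref{eq_cb}),
	\[
		C(K, \Omega) = \int_G (dd^c h_K)^n \leq (1 + \epsilon)^n \int_G (dd^c u_K)^n = (1 + \epsilon)^n C_b(K, \Omega).
	\]
	Letting $\epsilon \to 0$, we obtain 2).
\end{proof}

\section{On the range of validity of the classical formula}\label{sect_range}

We finish by proving Corollary \ref{cor_classes} and by giving three hyperconvex examples in which (\ref{eq_kz}) fails.
The use of a Hartogs set below goes back to Bremermann \cite{Brem}, and we compute its hull in the manner of Rosay \cite{Rosay}.
For related results on hulls in smoothly bounded domains, see \cite{Catlin, HS}.

\begin{proof}[Proof of Corollary \ref{cor_classes}]
	In each case $\Omega$ turns out to be a relatively compact hyperconvex domain in a Stein manifold, hence Stein.
	It then suffices to verify condition 3) of Theorem \ref{thm_crit}.

	In case b), fix $x \in \Omega$ and let $\rho := \sup \{ \log |f| : f \in H^{\infty}(\Omega),\ \|f\|_{\Omega} \leq 1,\ f(x) = 0 \}$.
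	The assumption means that $\rho$ is a negative exhaustion function, and $\max\{\rho, -1\}$ is continuous and psh.

	In case c), let $\rho$ be the defining function on $\Omega'$.
	In case a), by Diederich-Forn\ae ss \cite{DF}, there is a continuous function $\rho$ on $\overline{\Omega}$ which is negative and psh on $\Omega$ and vanishes on $\partial \Omega$.
	In both cases, let $\mathscr{A}$ be the algebra of functions continuous on $\overline{\Omega}$ and holomorphic on $\Omega$, and put
	\begin{align*}
		L &:= \big\{ (z, w) \in \overline{\Omega} \times \comp : |w| \leq e^{-\rho(z)} \big\},
		\\
		\widehat{L} &:= \big\{ x \in \overline{\Omega} \times \comp : |G(x)| \leq \|G\|_L \text{ for all } G \in \mathscr{A}[w] \big\}.
	\end{align*}
	We claim that $\widehat{L} = L$.
	In case c), the function $|w| e^{\rho}$ is psh on the Stein manifold $\Omega' \times \comp$, where holomorphic and psh hulls coincide \cite{Horm}.
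	The claim follows by truncating power series in $w$.

	In case a), Hakim-Sibony \cite{HS} proved that every character of $\mathscr{A}$ is the evaluation at a point of $\overline{\Omega}$.
	So $\widehat{L}$ is the spectrum of the closure $\mathscr{B}$ of $\mathscr{A}[w]$ in $\mathscr{C}(L)$.
	By Sibony \cite[Theorem 2.2]{Sib87}, $\rho$ is a uniform limit on $\overline{\Omega}$ of functions $\rho'$ which are smooth and psh near $\overline{\Omega}$.
	Suppose that $\widehat{L} \neq L$.
	For $\rho'$ close to $\rho$ and small $\eta > 0$, the strictly psh function $|w|^2 e^{2\rho'} + \eta(|z|^2 + |w|^2)$ attains its maximum over $\widehat{L}$ at a point $x \notin L$.
	Its Levi polynomial $q$ at $x$ satisfies $q(x) = 0$, and $\operatorname{Re} q < 0$ on a punctured neighborhood of $x$ in $\widehat{L}$.
	Thus $e^q \in \mathscr{B}$ peaks locally at $x$.
	By Rossi \cite{Rossi}, a local peak point in the spectrum of a uniform algebra is a peak point.
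	All peak points of $\mathscr{B}$ lie in $L$, and this contradiction proves the claim.

	Fix $z_0 \in \Omega$ and $\eta > 0$, and put $w_0 := e^{\eta - \rho(z_0)}$.
	By the claim, after passing to a power, we find $G = \sum g_k w^k \in \mathscr{A}[w]$ with $\|G\|_L \leq 1$ and $|G(z_0, w_0)| > \sum_{k \geq 0} e^{-k\eta}$.
	Cauchy's inequalities give $|g_k| \leq e^{k\rho}$ on $\Omega$.
	In particular $|g_0| \leq 1$, so $|g_k(z_0)| w_0^k > e^{-k\eta}$ for some $k \geq 1$.
	For this $k$,
	\[
		\frac{1}{k} \log |g_k| \leq \rho \ \text{ on } \Omega, \qquad \frac{1}{k} \log |g_k(z_0)| > \rho(z_0) - 2\eta.
	\]
	As $z_0$ and $\eta$ are arbitrary, $\rho$ itself has the form required in 3).
\end{proof}

\begin{exm}\label{ex_myr}
	\textit{The limit can lie strictly inside (\ref{eq_fin}).}
	We use a surface of the type introduced by Myrberg.
	Let $g$ be holomorphic on the unit disc $\disc$, with simple zeros exactly at the points $1 - 1/j$, $j \geq 2$.
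	Consider the hyperconvex Riemann surface $\Omega := \{ (z, w) \in \disc \times \comp : w^2 = g(z) \}$ and $K := \Omega \cap \{ |z| \leq e^{-1} \}$.
	For $f \in H^{\infty}(\Omega)$, the function $(f(z, w) - f(z, -w))^2$ belongs to $H^{\infty}(\disc)$ and vanishes on a sequence violating the Blaschke condition.
	So $f$ depends only on $z$.
	Hence $Y = \disc \setminus g^{-1}(0)$, $u_K = \max\{ \log |z|, -1 \}$ and $C_b(K, \Omega) = 1$.
	On the other hand, $C(K, \widehat{\Omega}) = C(K, \Omega) = 2$.
	Since $H^{\infty}(\Omega)$ does not separate points, $\Omega$ is not relatively compact in any Stein manifold, and $\underline{C}(K, \Omega) = 0$.
\end{exm}

\begin{exm}
	\textit{Formula (\ref{eq_kz}) can fail on a bounded contractible hyperconvex domain in $\comp^2$.}
	Sibony \cite{Sib75} constructed a bounded continuous subharmonic function $V \geq 0$ on $\disc$, $V \not\equiv 0$, such that every bounded holomorphic function on $\Omega := \{ |z| < 1,\ |w| < e^{-V(z)} \}$ extends to $\disc^2$ with the same bound.
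	The function $\max\{ \log |z|, \log |w| + V(z), -1 \}$ shows that $\Omega$ is hyperconvex.
	Any negative function $(\sup a_j \log |f_j|)^*$ on $\Omega$ extends to a negative psh function on $\disc^2$, so it does not tend to $0$ at the points of $\partial \Omega \cap \disc^2$.
	By Theorem \ref{thm_crit}, (\ref{eq_kz}) fails for every non-pluripolar $K$.
\end{exm}

In the last example, the limit is still given by a relative capacity, that of $K$ in the domain to which the bounded holomorphic functions extend.
This is not a general rule.

\begin{exm}\label{ex_plane}
	\textit{Formula (\ref{eq_kz}) can fail on a bounded hyperconvex plane domain although its bounded holomorphic functions do not extend simultaneously across any boundary point.}
	Let $K := \{ |z| \leq 1/4 \}$, and let $E \subset [1/2, 3/4]$ be an affine copy of the ternary Cantor set.
	In the half-annulus $\{ 1/3 < |z| < 9/10,\ \operatorname{Im} z > 0 \}$, choose disjoint closed discs with centers $p_j$ and radii $2R_j$, such that the set of limit points of $(p_j)$ is $E$.
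	Choose $c_j > 0$ so small that the negative subharmonic function
	\[
		\psi(z) := \sum c_j \log \frac{|z - p_j|}{2}
	\]
	is at least $-1/10$ on the lower half of $\disc$.
	Then choose $0 < r_j \leq 2^{-j} R_j$, $j \geq 1$, so small that $\psi \leq -1$ on the closed disc $D_j$ with center $p_j$ and radius $r_j$.
	Put $\Omega := \disc \setminus (E \cup \bigcup D_j)$.

	All boundary points of $\Omega$ are regular for the Dirichlet problem, so $\Omega$ is hyperconvex.
	Every neighborhood of a boundary point contains some $p \notin \overline{\Omega}$, and $1/(z - p) \in H^{\infty}(\Omega)$.
	This rules out simultaneous extension.

	Let $f \in H^{\infty}(\Omega)$ satisfy $\|f\|_{\Omega} \leq 1$ and $\|f\|_K \leq e^{-t}$, and let $f_j$ be the principal part of its Laurent series around $D_j$.
	By Cauchy's formula, the regular part is bounded by $2$ on $\{ |z - p_j| \leq R_j \}$.
	The Schwarz lemma then gives $|f_j| \leq 3r_j/|z - p_j|$ outside $D_j$, and so $\sum |f_j| \leq 6$ on $\Omega$.
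	Since $E$ has zero length, Painlev\'e's theorem shows that $f^{(m)} := f - \sum_{j > m} f_j$ extends holomorphically to $\disc \setminus (D_1 \cup \cdots \cup D_m)$, where it is bounded by $7$.
	Moreover, $f^{(m)} \to f$ locally uniformly on $\Omega$, so $\|f^{(m)}\|_K \leq 7 e^{-t}$ for large $m$.
	The maximum principle on $\disc \setminus (K \cup D_1 \cup \cdots \cup D_m)$ yields
	\[
		\frac{1}{t} \log \frac{|f^{(m)}|}{7} + \psi \leq \frac{\log |z|}{\log 4}.
	\]
	Let $m \to \infty$, and remove the factor $7$ by applying the result to the powers of $f$.
	We obtain $u_K \leq \log |z|/\log 4 + 1/10$ on the open lower half of $\disc \setminus K$.
	As $\log(3/4)/\log 4 < -1/5$, the function $u_K$ does not tend to $0$ at the points of $E$, whereas $h_K$ does.
	By Proposition \ref{prop_rigid} and Theorem \ref{thm_crit}, (\ref{eq_kz}) fails for every non-polar compact subset of $\Omega$.
\end{exm}

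\end{document}
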